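\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{prob}{Problem}
\newtheorem{theoalpha}{Theorem}
\renewcommand{\thetheoalpha}{\Alph{theoalpha}}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\vep}{\varepsilon}
\newcommand{\bN}{\mathbb N}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\M}{\mathsf M}
\newcommand{\sd}{\mathsf d}
\newcommand{\tree}{\mathsf T}
\newcommand{\co}{\mathrm c_0}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
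\newcommand{\eqd}{\stackrel{\mathrm{def}}{=}}

\begin{document}

\title[An affine Dvoretzky theorem]{An affine Dvoretzky theorem and the geometry common to all Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An infinite-dimensional version of Dvoretzky's theorem is proved: the unit ball of every infinite-dimensional Banach space contains a convex set that is mapped onto the open unit ball of $\ell_2$ by a $\frac12$-H\"older affine map. The exponent $\frac12$ and the H\"older constant $\sqrt2$ are optimal. The separable spaces that arise from every infinite-dimensional Banach space through uniformly continuous affine maps are shown to be exactly Pisier's uniformly curved spaces. As an application, every separable metric space with Yu's property A embeds coarsely into every infinite-dimensional Banach space, and Assouad-type embeddings and compression rate bounds are obtained for arbitrary infinite-dimensional targets. The proofs rest on an exact analogue of the Gram--Schmidt process that is valid for every norm.
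\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Dvoretzky's theorem \cite{Dvo61} states that the finite-dimensional subspaces of $\ell_2$ can be found, almost isometrically, in every infinite-dimensional Banach space. It places Hilbert space at the bottom of the local theory, and it raises a basic question: is there a sense in which \emph{the whole of} $\ell_2$ is present in every infinite-dimensional Banach space?

For bounded linear maps the answer is negative, even if subspaces and quotients are combined, since $\ell_2$ is not a quotient of a subspace of $\co$. The positive results that follow from Dvoretzky's theorem involve compactness. Bellenot \cite{Bel75} showed that every compact operator on $\ell_2$ factors through a subspace of any given infinite-dimensional Banach space. A metric counterpart is due to Ostrovskii (see \cite{COO25} for an almost isometric version).

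\begin{theo}\label{thm:Ost}\cite{Ost09}
A locally finite metric space that embeds coarsely into $\ell_2$ embeds coarsely into every infinite-dimensional Banach space.
\end{theo}

Here a map $f$ from a metric space $(\M,\sd)$ to a Banach space is a \emph{coarse embedding} if
\[
\rho(\sd(x,y))\le\norm{f(x)-f(y)}\le\omega(\sd(x,y))\qquad(x,y\in\M)
\]
for some non-decreasing $\rho,\omega\colon[0,\infty)\to[0,\infty)$ with $\rho$ unbounded. We call $\rho$ a compression rate of $f$. It was conjectured for some time that $\ell_2$ itself embeds coarsely into every infinite-dimensional Banach space. Baudier, Lancien, and Schlumprecht disproved this with Tsirelson's original space $T^*$ \cite{Tsi74}. They also found that the countably branching trees $\tree_k^\omega$ of height $k$ do embed, although they are not locally finite.

\begin{theo}\label{thm:BLS}\cite{BLS18}
The space $\ell_2$ does not embed coarsely into $T^*$, and its unit ball does not embed uniformly into $T^*$. The trees $\{\tree_k^\omega\}_{k\ge1}$ embed equi-coarsely into every infinite-dimensional Banach space.
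\end{theo}

How well these trees can embed is governed by the asymptotic geometry of the target. Baudier and Gartland quantified this with their notion of umbel convexity. We record a special case.

\begin{theo}\label{thm:BG}\cite{BG24}
Let $p\in(1,\infty)$. If $\{\tree_k^\omega\}_{k\ge1}$ embeds equi-coarsely, with compression rate $\rho$, into a Banach space with property $(\beta_p)$, such as $\ell_p$, then
\begin{equation}\label{eq:BG}
\int_1^\infty\Big(\frac{\rho(t)}{t}\Big)^p\frac{dt}{t}<\infty.
\end{equation}
\end{theo}

In this article we show that the basic question has a positive answer once linearity is kept and boundedness is weakened to uniform continuity on a bounded convex set. All Banach spaces are real, and Hilbert norms are written $|\cdot|$.

\begin{defi}
A Banach space $\Y$ is an \emph{affine subquotient} of a Banach space $\X$ if there are a bounded convex set $K\subset\X$ and a uniformly continuous affine map $\Phi\colon K\to\Y$ whose range has non-empty interior.
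\end{defi}

Quotients of subspaces are affine subquotients. If $\Phi$ were not required to be affine the notion would carry no information, because every infinite-dimensional Banach space admits a Lipschitz map onto every separable one \cite{Bat97}. With this requirement it is rather rigid. For instance, a continuous affine map on a closed convex set is weakly continuous, so affine subquotients of reflexive spaces are reflexive. Our main result is the following.

\begin{theoalpha}\label{thm:A}
Let $\X$ be an infinite-dimensional Banach space. There are a symmetric convex set $K\subset B_\X$ and an affine map $\Phi$ from $K$ onto the open unit ball of $\ell_2$ such that
\[
|\Phi(x)-\Phi(y)|\le\sqrt2\,\norm{x-y}^{1/2}\qquad(x,y\in K).
\]
The constant $\sqrt2$ is optimal for every $\X$, and the exponent $\frac12$ is optimal for $\X=\co$.
\end{theoalpha}

Two linear consequences are given in Section \ref{sec:affine}. The inner product of $\ell_2$ is uniformly approximable, on the whole unit ball, by the duality between $\X$ and $\X^*$. Also, a closed, injective, and surjective operator ideal that contains the identity of some infinite-dimensional space must contain the identity of $\ell_2$.

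Theorem \ref{thm:A} makes it possible to determine all the spaces that are common to every infinite-dimensional Banach space in this sense. The answer is a class that Pisier \cite{Pis10} introduced in response to a question of V.~Lafforgue. For $\vep>0$, let $\Delta_\Y(\vep)$ be the supremum of the norms of
\[
T\otimes\mathrm{Id}_\Y\colon L_2(\nu;\Y)\to L_2(\mu;\Y),
\]
where $\mu,\nu$ are measures on finite sets and $T$ has norm at most $1$ between the scalar $L_1$-spaces, at most $1$ between the scalar $L_\infty$-spaces, and at most $\vep$ between the scalar $L_2$-spaces. The space $\Y$ is \emph{uniformly curved} if $\Delta_\Y(\vep)\to0$ as $\vep\to0$. Uniformly curved spaces are super-reflexive. They include the $\theta$-Hilbertian spaces, and in particular $L_p$ and the Schatten class $S_p$ for $p\in(1,\infty)$ (see \cite{Pis10}).

\begin{theoalpha}\label{thm:B}
For a separable Banach space $\Y$, the following assertions are equivalent.
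\begin{enumerate}[(i)]
\item $\Y$ is an affine subquotient of every infinite-dimensional Banach space.
\item $\Y$ is an affine subquotient of $\ell_2$.
\item $\Y$ is uniformly curved.
\end{enumerate}
\end{theoalpha}

We now return to coarse geometry. Yu \cite{Yu00} introduced property A as a sufficient condition for coarse embeddability into Hilbert space (the definition is recalled in Section \ref{sec:coarse}). In view of Theorem \ref{thm:BLS}, one cannot pass from Hilbert space to a general target by composing embeddings. Yu's theorem nevertheless holds for every target.

\begin{theoalpha}\label{thm:C}
Every separable metric space with property A embeds coarsely into every infinite-dimensional Banach space.
\end{theoalpha}

For locally finite spaces this follows from Yu's theorem and Theorem \ref{thm:Ost}. It is also elementary when the partitions of unity that witness property A have uniformly bounded multiplicity, as they do for trees: their members can then be attached to the vectors of a basic sequence. Theorem \ref{thm:C} assumes neither. The difficulty is that an average of many terms of a basic sequence may have arbitrarily small norm.

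There is a quantitative version for spaces with \emph{linear property A}, a scale-invariant condition defined in Section \ref{sec:rates}. It holds for all spaces of finite Nagata dimension, and in particular for all trees.

\begin{theoalpha}\label{thm:D}
Let $(\M,\sd)$ be a separable metric space that has linear property A with constant $L\ge1$, and let $\X$ be an infinite-dimensional Banach space.
\begin{enumerate}[(i)]
\item For every $\theta\in(0,1)$, the snowflake $(\M,\sd^\theta)$ embeds into $\X$ with bi-Lipschitz distortion $O\big(L^2/(1-\theta)\big)$.
\item If $\rho\colon[1,\infty)\to(0,\infty)$ is non-decreasing and satisfies \eqref{eq:BG} with $p=1$, then there is a Lipschitz map $F\colon\M\to\X$ such that $\norm{F(x)-F(y)}\ge\rho(\sd(x,y))$ whenever $\sd(x,y)\ge1$.
\end{enumerate}
\end{theoalpha}

Thus the integral test of Theorem \ref{thm:BG}, taken at its endpoint $p=1$, is sufficient for every target. No larger exponent has this property (Remark \ref{rem:sharp}).

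All of the above is derived from one exact statement, in which nothing is assumed about the norm.

\begin{theoalpha}\label{thm:E}
Let $\{x_n\}_{n\in\bN}$ be linearly independent vectors in a Banach space $\X$, and let $\{h_n\}_{n\in\bN}$ be linearly independent vectors in a Hilbert space. There are $u_n\in\spn\{x_1,\dots,x_n\}$ and $v_n\in\X^*$ such that for all $m,n\in\bN$,
\begin{equation}\label{eq:gram}
\norm{u_n}=\norm{v_n}=|h_n|\qquad\text{and}\qquad v_m(u_n)+v_n(u_m)=2\ip{h_m}{h_n}.
\end{equation}
\end{theoalpha}

In other words, every positive definite matrix is the symmetric part of the matrix formed by some vectors and their norming functionals. Prescribing only the symmetric part turns the search for the next pair $(u_n,v_n)$ into a monotone equation. The method of Minty and Browder \cite{Min62,Bro63} solves such an equation with no loss in the constants, and this is what allows infinitely many steps. Dvoretzky's theorem is not used.

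Our results do not determine which Banach spaces contain $\ell_2$ coarsely, and Theorem \ref{thm:C} gives only a sufficient condition. These matters are discussed in Section \ref{sec:conclusion}.

\section{Gram matrices in an arbitrary Banach space}
\label{sec:gram}

This section is devoted to the proof of Theorem \ref{thm:E}. The duality map of $\X$ is given by
\[
J(u)\eqd\{v\in\X^*\colon\norm v=\norm u,\ v(u)=\norm u^2\}.
\]
It is classical that $J(u)$ is the subdifferential at $u$ of the convex function $\psi\eqd\frac12\norm\cdot^2$ (see \cite{Phe93}). The first lemma is a finite-dimensional instance of the Minty--Browder theorem. We include a proof because we need continuity in a parameter.

\begin{lemm}\label{lem:monotone}
Let $E$ be a finite-dimensional subspace of $\X$, let $\xi\in E^*$, and let $B$ be a bilinear form on $E$ with $B(e,e)>0$ for all $e\neq0$. For every $w\in\X$ there is a unique $e=e(w)\in E$ such that some $v\in J(w+e)$ satisfies
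\begin{equation}\label{eq:monotone}
v(f)+B(f,e)=\xi(f)\qquad(f\in E).
\end{equation}
Moreover, the map $w\mapsto e(w)$ is continuous.
\end{lemm}

\begin{proof}
Define $\varphi_w(e)\eqd\psi(w+e)$ for $e\in E$. We first note that
\[
\partial\varphi_w(e)=\{v|_E\colon v\in J(w+e)\}.
\]
One inclusion is clear. Conversely, an element of $\partial\varphi_w(e)$ is dominated on $E$ by the directional derivative of $\psi$ at $w+e$, which is a continuous sublinear function on $\X$. A Hahn--Banach extension dominated by this function belongs to $\partial\psi(w+e)=J(w+e)$.

Equip $E$ with the inner product $[e,f]\eqd\frac12(B(e,f)+B(f,e))$, write $|\cdot|_E$ for its norm, and use it to identify $E^*$ with $E$. Then $B(f,e)=[f,e+Se]$ for a skew-symmetric operator $S$ on $E$, and the condition in the lemma becomes
\begin{equation}\label{eq:inclusion}
\xi-e-Se\in\partial\varphi_w(e).
\end{equation}
For $\tau>0$ and $y\in E$, let $P_\tau(y)$ be the minimizer of $\tau\varphi_w+\frac12|\cdot-y|_E^2$. Thus $e=P_\tau(y)$ if and only if $y-e\in\tau\partial\varphi_w(e)$, and $P_\tau$ is $1$-Lipschitz because $\partial\varphi_w$ is monotone. Hence \eqref{eq:inclusion} is equivalent to
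\[
e=P_\tau\big((1-\tau)e-\tau Se+\tau\xi\big).
\]
Since $S$ is skew-symmetric,
\[
|(1-\tau)e-\tau Se|_E^2\le\big((1-\tau)^2+\tau^2\norm S^2\big)|e|_E^2.
\]
The factor on the right is less than $1$ for small $\tau$, and the contraction principle gives existence and uniqueness.

We turn to continuity. For $e=e(w)$, the inclusion \eqref{eq:inclusion} means that
\begin{equation}\label{eq:variational}
\varphi_w(f)-\varphi_w(e)\ge[\xi-e-Se,f-e]\qquad(f\in E).
\end{equation}
The choice $f=0$ gives $|e|_E^2-[\xi,e]\le\frac12\norm w^2$, so $e(\cdot)$ is bounded on bounded sets. Now let $e'=e(w')$. Adding \eqref{eq:variational} with $f=e'$ to the same inequality with the roles of $w$ and $w'$ exchanged, we get
\[
|e-e'|_E^2\le\big(\varphi_w(e')-\varphi_{w'}(e')\big)+\big(\varphi_{w'}(e)-\varphi_w(e)\big).
\]
When $w,w'$ range over a bounded set, the right-hand side is $O(\norm{w-w'})$.
\end{proof}

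The second lemma is the inductive step.

\begin{lemm}\label{lem:step}
Let $n\ge0$, and let $h_1,\dots,h_n,h$ be linearly independent vectors in a Hilbert space $\cH$. Suppose that $u_1,\dots,u_n$ is a basis of a subspace $E\subset\X$, that $v_1,\dots,v_n\in\X^*$, and that
\[
v_i(u_j)+v_j(u_i)=2\ip{h_i}{h_j}\qquad(1\le i,j\le n).
\]
Then for every $z\in\X\setminus E$ there are $t>0$, $u\in tz+E$, and $v\in J(u)$ such that $\norm u=|h|$ and
\[
v(u_j)+v_j(u)=2\ip h{h_j}\qquad(1\le j\le n).
\]
\end{lemm}

\begin{proof}
Define linear maps $V\colon E\to\X^*$ and $R\colon E\to\cH$ by $Vu_j=v_j$ and $Ru_j=h_j$, and let $B(f,e)\eqd(Vf)(e)$ for $e,f\in E$. The hypothesis gives $B(e,e)=|Re|^2$, which is positive for $e\neq0$. In particular, $e\mapsto B(\cdot,e)$ is a bijection from $E$ onto $E^*$. After subtracting an element of $E$ from $z$, we may therefore assume that
\begin{equation}\label{eq:z}
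(Vf)(z)=0\qquad(f\in E).
\end{equation}

For $t\ge0$, apply Lemma \ref{lem:monotone} with $\xi(f)\eqd2\ip h{Rf}$ and $w=tz$, and put $u(t)\eqd tz+e(tz)$. The curve $t\mapsto u(t)$ is continuous. By \eqref{eq:monotone} and \eqref{eq:z}, there is $v(t)\in J(u(t))$ such that
\begin{equation}\label{eq:curve}
v(t)(f)+(Vf)(u(t))=2\ip h{Rf}\qquad(f\in E).
\end{equation}
So every point of the curve satisfies the required linear equations, and it remains to adjust the norm.

Since $u(0)\in E$, we may take $t=0$ and $f=u(0)$ in \eqref{eq:curve}. This yields
\[
\norm{u(0)}^2=2\ip h{Ru(0)}-|Ru(0)|^2=|h|^2-|h-Ru(0)|^2<|h|^2,
\]
where the strict inequality holds because $h\notin R(E)$. On the other hand, $\norm{u(t)}\ge t\dist(z,E)$ tends to infinity with $t$. By the intermediate value theorem, $\norm{u(t)}=|h|$ for some $t>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:E}]
Apply Lemma \ref{lem:step} for $n=0,1,2,\dots$ with $h=h_{n+1}$ and $z=x_{n+1}$, and call the resulting pair $(u_{n+1},v_{n+1})$. Since $t>0$ at each step, $u_1,\dots,u_n$ is a basis of $\spn\{x_1,\dots,x_n\}$, and the construction can be continued. The equality $\norm{v_n}=|h_n|$ and the case $m=n$ of \eqref{eq:gram} hold because $v_n\in J(u_n)$.
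\end{proof}

\section{Hilbert space is an affine subquotient of every infinite-dimensional space}
\label{sec:affine}

We will use Theorem \ref{thm:E} only through the next proposition. We denote by $\{e_n\}_{n\in\bN}$ the canonical basis of $\ell_1$ or $\ell_2$.

\begin{prop}\label{prop:domination}
Let $\X$ be an infinite-dimensional Banach space, let $\cH$ be a Hilbert space, and let $A\colon\ell_1\to\cH$ be a bounded operator with $|Ae_n|<1$ for all $n$. There is an operator $U\colon\ell_1\to\X$ of norm $1$ such that
\begin{equation}\label{eq:domination}
|Aa|^2\le\norm a_1\,\norm{Ua}\qquad(a\in\ell_1).
\end{equation}
\end{prop}

\begin{proof}
The vectors $h_n\eqd\big(Ae_n,(1-|Ae_n|^2)^{1/2}e_n\big)\in\cH\oplus_2\ell_2$ have norm $1$ and are linearly independent. Let $u_n,v_n$ be given by Theorem \ref{thm:E}, and set $Ua\eqd\sum_na_nu_n$ and $Va\eqd\sum_na_nv_n$. Both operators have norm $1$. By \eqref{eq:gram},
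\[
|Aa|^2\le\Big|\sum_na_nh_n\Big|^2=\sum_{m,n}a_ma_nv_m(u_n)=(Va)(Ua)\le\norm a_1\norm{Ua}.\qedhere
\]
\end{proof}

Recall that if $\{y_n\}_{n\in\bN}$ is a dense sequence in the open unit ball of a Banach space $\Y$, then the operator $Q\colon\ell_1\to\Y$ given by $Qe_n=y_n$ maps the open unit ball of $\ell_1$ onto that of $\Y$. We will call $Q$ a \emph{standard quotient map}.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Apply Proposition \ref{prop:domination} to a standard quotient map $Q\colon\ell_1\to\ell_2$, and let
\[
K\eqd\{Ua\colon\norm a_1<1\}.
\]
If $\norm a_1,\norm b_1<1$, then \eqref{eq:domination} gives
\[
|Qa-Qb|^2\le2\norm{Ua-Ub}.
\]
Hence $\Phi(Ua)\eqd Qa$ is well defined on $K$ and has all the required properties.

Any subset of $B_\X$ has diameter at most $2$, while the Hilbert ball has diameter $2$, so the constant cannot be less than $\sqrt2$. The statement about the exponent is Proposition \ref{prop:sharp} below.
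\end{proof}

\begin{prop}\label{prop:sharp}
Let $K\subset\co$ be bounded and convex. If $\Phi\colon K\to\ell_2$ is a $\theta$-H\"older affine map whose range has non-empty interior, then $\theta\le\frac12$.
\end{prop}

\begin{proof}
After translating and dilating $\Phi$, we can find $x_n\in K$ such that $\{\Phi(x_n)\}_{n\in\bN}$ is orthonormal. Passing to a subsequence, we may assume that $\{x_n\}_{n\in\bN}$ converges coordinatewise. The differences $x_{2n}-x_{2n-1}$ are then bounded and coordinatewise null. By a gliding hump argument, there are $n_1<n_2<\dots$ and $C<\infty$ such that $\norm{\sum_{j=1}^k(x_{2n_j}-x_{2n_j-1})}\le C$ for all $k$. The points
\[
\frac1k\sum_{j=1}^kx_{2n_j}\qquad\text{and}\qquad\frac1k\sum_{j=1}^kx_{2n_j-1}
\]
belong to $K$ and are at distance at most $C/k$, while their images are at distance $\sqrt{2/k}$. Letting $k\to\infty$ gives $\theta\le\frac12$.
\end{proof}

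The dual form of Theorem \ref{thm:A} is an approximate factorization of the inner product.

\begin{coro}\label{cor:factorization}
Let $\X$ be an infinite-dimensional Banach space and $\vep>0$. There are maps $u$ and $v$ from the open unit ball of $\ell_2$ to $B_\X$ and $\frac1{4\vep}B_{\X^*}$, respectively, such that for all $x,y$ in this ball,
\[
\big|v(y)(u(x))-\ip xy\big|\le\vep.
\]
\end{coro}

\begin{proof}
Let $Q$ and $U$ be as in the proof of Theorem \ref{thm:A}. By \eqref{eq:domination},
\[
|Qa|\le\vep\norm a_1+\frac1{4\vep}\norm{Ua}\qquad(a\in\ell_1).
\]
Equip $\ell_1\oplus\X$ with the norm $\vep\norm a_1+\frac1{4\vep}\norm w$. If $|y|<1$, the functional $(a,Ua)\mapsto\ip{Qa}y$ has norm at most $1$ on the graph of $U$. Extend it by the Hahn--Banach theorem, and let $v(y)$ be the restriction of the extension to $\X$. Then $\norm{v(y)}\le\frac1{4\vep}$ and
\begin{equation}\label{eq:approx}
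\big|\ip{Qa}y-v(y)(Ua)\big|\le\vep\norm a_1\qquad(a\in\ell_1).
\end{equation}
Finally, let $u(x)\eqd Ua$ for any $a$ with $\norm a_1<1$ and $Qa=x$.
\end{proof}

An operator ideal $\mathfrak I$ in the sense of \cite{Pie80} is \emph{closed} if it is stable under norm limits. It is \emph{injective} if $jT\in\mathfrak I$ implies $T\in\mathfrak I$ for every isomorphic embedding $j$, and \emph{surjective} if $Tq\in\mathfrak I$ implies $T\in\mathfrak I$ for every bounded linear surjection $q$. The compact, weakly compact, Banach--Saks, and Rosenthal operators form ideals with all three properties. The link between such ideals and inequalities like \eqref{eq:domination} is classical (see \cite[Section 20.7]{Jar81}).

\begin{coro}\label{cor:ideal}
If a closed, injective, and surjective operator ideal $\mathfrak I$ contains the identity of an infinite-dimensional Banach space $\X$, then it contains the identity of $\ell_2$.
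\end{coro}

\begin{proof}
Keep the notation of the previous proof and let $y_n=Qe_n$. The map $j\colon\ell_2\to\ell_\infty$ given by $jx\eqd(\ip x{y_n})_n$ is an isometric embedding. Define $W\colon\X\to\ell_\infty$ by $Ww\eqd(v(y_n)(w))_n$. Then $WU\in\mathfrak I$, and $\norm{jQ-WU}\le\vep$ by \eqref{eq:approx}. Since $\vep>0$ is arbitrary, $jQ\in\mathfrak I$. Injectivity gives $Q\in\mathfrak I$, and surjectivity then gives $\mathrm{Id}_{\ell_2}\in\mathfrak I$.
\end{proof}

\begin{rema}
None of the three hypotheses can be omitted. The completely continuous operators form a closed injective ideal containing $\mathrm{Id}_{\ell_1}$. The operators with completely continuous adjoint form a closed surjective ideal containing $\mathrm{Id}_{\co}$. The operators that factor through a quotient of a subspace of $\co$ form an injective and surjective ideal containing $\mathrm{Id}_{\co}$. None of these ideals contains $\mathrm{Id}_{\ell_2}$.
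\end{rema}

\section{A characterization of uniformly curved spaces}
\label{sec:curved}

In this section we prove Theorem \ref{thm:B}. The equivalence of (ii) and (iii) comes from a duality argument of the kind developed in \cite{Pis10}. What is new is that $\ell_2$ can be replaced by an arbitrary infinite-dimensional space. We begin with the duality.

\begin{lemm}\label{lem:curved}
Let $\Y$ be separable and uniformly curved, and let $Q\colon\ell_1\to\Y$ be a standard quotient map. For every $\eta>0$ there are $C<\infty$ and an operator $A\colon\ell_1\to\ell_2$ of norm at most $1$ such that
\[
\norm{Qa}\le\eta\norm a_1+C|Aa|\qquad(a\in\ell_1).
\]
\end{lemm}

\begin{proof}
Let $y_j=Qe_j$, and let $\{y_i^*\}_{i\in\bN}\subset B_{\Y^*}$ satisfy $\norm y=\sup_iy_i^*(y)$ for all $y\in\Y$. Choose $C>0$ with $2\Delta_\Y(1/C)<\eta$. For $n\in\bN$, let $\mathcal D_n$ be the open convex set of symmetric $2n\times2n$ matrices
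\[
G=\begin{pmatrix}D&H\\H^t&D'\end{pmatrix}\quad\text{with}\quad D_{ii}<C,\quad D'_{jj}<C,\quad|H_{ij}-y_i^*(y_j)|<\eta\quad(i,j\le n).
\]
We claim that $\mathcal D_n$ contains a positive semidefinite matrix.

Suppose not. By the separation theorem, there is a non-zero positive semidefinite matrix $Z$ with $\operatorname{tr}(ZG)\le0$ for all $G\in\mathcal D_n$. The off-diagonal entries of $D$ and $D'$ are unconstrained, so $Z$ has the form
\[
Z=\begin{pmatrix}\operatorname{diag}(p)&-m\\-m^t&\operatorname{diag}(q)\end{pmatrix},\qquad p_i,q_j\ge0.
\]
Taking the supremum over $G\in\mathcal D_n$, we obtain
\begin{equation}\label{eq:separation}
\eta\sum_{i,j}|m_{ij}|+\frac C2\Big(\sum_ip_i+\sum_jq_j\Big)\le\sum_{i,j}m_{ij}y_i^*(y_j).
\end{equation}
Since $Z\neq0$, this forces $m\neq0$, and we normalize so that $\sum_{i,j}|m_{ij}|=1$. Define measures on $\{1,\dots,n\}$ by
\[
\mu_i\eqd Cp_i+\sum_j|m_{ij}|\qquad\text{and}\qquad\nu_j\eqd Cq_j+\sum_i|m_{ij}|,
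\]
and discard the indices of measure zero. The right-hand side of \eqref{eq:separation} is at most $1$, so $\sum_i\mu_i+\sum_j\nu_j\le4$.

The operator $(Tf)(i)\eqd\mu_i^{-1}\sum_jm_{ij}f(j)$ has norm at most $1$ from $L_1(\nu)$ to $L_1(\mu)$ and from $L_\infty(\nu)$ to $L_\infty(\mu)$. As $Z$ is positive semidefinite, all scalar functions $f,g$ satisfy
\[
2\Big|\sum_{i,j}m_{ij}g(i)f(j)\Big|\le\sum_ip_ig(i)^2+\sum_jq_jf(j)^2\le\frac1C\Big(\norm g_{L_2(\mu)}^2+\norm f_{L_2(\nu)}^2\Big).
\]
Thus $T$ has norm at most $1/C$ from $L_2(\nu)$ to $L_2(\mu)$. Applying $T\otimes\mathrm{Id}_\Y$ to the function $j\mapsto y_j$ and pairing with $i\mapsto y_i^*$, we get
\[
\sum_{i,j}m_{ij}y_i^*(y_j)\le\Delta_\Y(1/C)\Big(\sum_i\mu_i\Big)^{1/2}\Big(\sum_j\nu_j\Big)^{1/2}\le2\Delta_\Y(1/C)<\eta.
\]
This contradicts \eqref{eq:separation} and proves the claim.

The matrices given by the claim have entries bounded by $C$. Along a subsequence of values of $n$, they converge entrywise to a positive semidefinite kernel on the disjoint union of two copies of $\bN$. Hence there are $\alpha_j,\beta_i\in B_{\ell_2}$ such that $|C\ip{\beta_i}{\alpha_j}-y_i^*(y_j)|\le\eta$ for all $i,j\in\bN$. The operator given by $Ae_j\eqd\alpha_j$ satisfies
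\[
y_i^*(Qa)\le\eta\norm a_1+C\ip{\beta_i}{Aa},
\]
and it remains to take the supremum over $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Fix a standard quotient map $Q\colon\ell_1\to\Y$. It is obvious that (i) implies (ii).

Assume (ii), and let $K\subset\ell_2$ and $\Phi\colon K\to\Y$ witness it. We may suppose that $\Phi(K)\supset B_\Y$. Pick $x_n^\pm\in K$ with $\Phi(x_n^\pm)=\pm Qe_n$, and define a bounded operator $A\colon\ell_1\to\ell_2$ by $Ae_n\eqd x_n^+-x_n^-$. If $a$ is finitely supported and $\norm a_1=1$, then the points $z^\pm\eqd\sum_{a_n\neq0}|a_n|x_n^{\pm\operatorname{sign}a_n}$ lie in $K$, and
\[
z^+-z^-=Aa,\qquad\Phi(z^+)-\Phi(z^-)=2Qa.
\]
Given $\eta>0$, uniform continuity therefore provides $\delta>0$ such that, for these $a$, the bound $|Aa|\le\delta$ implies $\norm{Qa}\le\eta$. Since $\norm Q\le1$, homogeneity and density give
\[
\norm{Qa}\le\eta\norm a_1+\delta^{-1}|Aa|\qquad(a\in\ell_1).
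\]
Now let $T$ be as in the definition of $\Delta_\Y(\vep)$, and write $T$ also for its vector-valued extensions. Taking absolute values of the entries of $T$ does not change its $L_1$- and $L_\infty$-norms, so by interpolation $T$ has norm at most $1$ on $\ell_1$-valued $L_2$. It has norm at most $\vep$ on $\ell_2$-valued $L_2$. Given $f\in L_2(\nu;\Y)$, write $f=Qg$ with $\norm g_1\le2\norm f$ pointwise. Then $Tf=QTg$ and
\[
\norm{Tf}_{L_2(\mu;\Y)}\le\eta\norm{Tg}_{L_2(\mu;\ell_1)}+\delta^{-1}\norm{TAg}_{L_2(\mu;\ell_2)}\le2\big(\eta+\vep\delta^{-1}\norm A\big)\norm f_{L_2(\nu;\Y)}.
\]
So $\limsup_{\vep\to0}\Delta_\Y(\vep)\le2\eta$ for every $\eta>0$, which is (iii).

Finally, assume (iii) and let $\X$ be infinite-dimensional. For $k\ge1$, let $C_k$ and $A_k$ be given by Lemma \ref{lem:curved} with $\eta=1/k$. The operator $Aa\eqd(2^{-k}A_ka)_{k\ge1}$ takes values in the Hilbert space $\ell_2(\ell_2)$ and has norm less than $1$. If $U\colon\ell_1\to\X$ is given by Proposition \ref{prop:domination}, then for all $k\ge1$ and $a,b\in B_{\ell_1}$,
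\[
\norm{Qa-Qb}\le\frac2k+2^kC_k\big(2\norm{Ua-Ub}\big)^{1/2}.
\]
It follows that $Ua\mapsto Qa$ is a well-defined, uniformly continuous affine map on $U(B_{\ell_1})$. Its range contains the open unit ball of $\Y$, and (i) holds.
\end{proof}

\section{Property A implies coarse embeddability into every infinite-dimensional space}
\label{sec:coarse}

Let $(\M,\sd)$ be a metric space. A \emph{kernel of radius $S$} on $\M$ is a family $\{\mu_x\}_{x\in\M}$ of probability vectors in $\ell_1(\M)$ such that $\mu_x$ is supported in the closed ball of radius $S$ about $x$.

\begin{defi}
The space $\M$ has \emph{property A} if for all $r,\vep>0$ there is a kernel of finite radius such that $\norm{\mu_x-\mu_y}_1\le\vep$ whenever $\sd(x,y)\le r$.
\end{defi}

This is the form of the definition suited to spaces without bounded geometry. It is a reformulation of exactness in the sense of \cite{DG07}, and Yu's original condition \cite{Yu00} implies it.

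From now on $\M$ is separable and $Z$ is a fixed countable dense subset. A kernel of radius $S>0$ can be pushed forward by a map $\M\to Z$ that moves each point by at most $S$. This at most doubles the radius and does not increase the $\ell_1$-distances. We will therefore assume that all kernels take their values in $\ell_1(Z)$.

The first lemma treats a single scale. A kernel at a larger scale produces a Hilbert-valued map, as in Yu's argument. A kernel at the given scale then lifts this map approximately to the unit ball of $\ell_1$, where Proposition \ref{prop:domination} applies.

\begin{lemm}\label{lem:scale}
Let $\{\mu_x\}$ and $\{\nu_x\}$ be kernels on $\M$ of radii $S$ and $S'$, and suppose that $\norm{\nu_x-\nu_y}_1\le\frac1{25}$ whenever $\sd(x,y)\le S$. Let $\cN$ be a closed subspace of infinite codimension in a Banach space $\X$. There is a map $f\colon\M\to B_\X$ such that for all $x,y\in\M$,
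\[
\norm{f(x)-f(y)}\le\norm{\mu_x-\mu_y}_1,
\]
and
\[
\dist\big(f(x)-f(y),\cN\big)\ge\tfrac14\qquad\text{if }\sd(x,y)>2S'.
\]
\end{lemm}

\begin{proof}
The vectors $g_x\eqd\sqrt{\nu_x}\in\ell_2(Z)$ have norm $1$ and satisfy $|g_x-g_y|^2\le\norm{\nu_x-\nu_y}_1$. Hence $|g_x-g_y|\le\frac15$ if $\sd(x,y)\le S$. If $\sd(x,y)>2S'$, then $g_x$ and $g_y$ have disjoint supports, so $|g_x-g_y|=\sqrt2$.

Let $c\eqd(\sqrt2-\frac25)^{-1}$, which is less than $1$, and define $A\colon\ell_1(Z)\to\ell_2(Z)$ by $Ae_z\eqd cg_z$. As $\{\mu_x\}$ has radius $S$, we have $|A\mu_x-cg_x|\le c/5$. Consequently,
\[
|A(\mu_x-\mu_y)|\ge c\big(\sqrt2-\tfrac25\big)=1\qquad\text{if }\sd(x,y)>2S'.
\]
Apply Proposition \ref{prop:domination} to $A$ and the space $\X/\cN$ (if $Z$ is finite, extend $A$ by zero). Since $\norm{\mu_x-\mu_y}_1\le2$, the resulting operator $U$ satisfies $\norm{U(\mu_x-\mu_y)}\ge\frac12$ when $\sd(x,y)>2S'$. For each $z\in Z$, choose a representative $w_z\in B_\X$ of the coset $\frac12Ue_z$. The map $f(x)\eqd\sum_{z\in Z}\mu_x(z)w_z$ has both properties.
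\end{proof}

The scales will be added up as in Assouad's embedding \cite{Ass83}, and a chain of subspaces will prevent them from cancelling. Let $\X$ be infinite-dimensional. Take a basic sequence $\{x_i\}_{i\in\bN}$ in $\X$ and a partition of $\bN$ into infinite sets $\{I_n\}_{n\in\bZ}$, and put
\[
\X_n\eqd\overline{\spn}\Big\{x_i\colon i\in\bigcup_{m\ge n}I_m\Big\}.
\]
Then $\X_{n+1}$ is a closed subspace of infinite codimension in $\X_n$. Fix also a base point $o\in\M$.

\begin{lemm}\label{lem:glue}
Let $n$ range over an interval of $\bZ$, let $f_n\colon\M\to B_{\X_n}$, and let $\lambda_n>0$ satisfy $\lambda_{n+1}\ge17\lambda_n$. Suppose that the series
\begin{equation}\label{eq:F}
F(x)\eqd\sum_n\lambda_n\big(f_n(x)-f_n(o)\big)
\end{equation}
converges absolutely for every $x\in\M$. If $\dist\big(f_n(x)-f_n(y),\X_{n+1}\big)\ge\frac14$, then $\norm{F(x)-F(y)}\ge\lambda_n/8$.
\end{lemm}

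\begin{proof}
The terms of index greater than $n$ belong to $\X_{n+1}$, and $\sum_{m<n}\lambda_m\le\lambda_n/16$. Therefore
\[
\norm{F(x)-F(y)}\ge\frac{\lambda_n}4-2\sum_{m<n}\lambda_m\ge\frac{\lambda_n}8.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $r_1=1$. Using property A, choose inductively $r_{n+1}\ge r_n+1$ and a kernel $\{\mu_x^n\}$ of radius $r_{n+1}$ such that
\[
\norm{\mu_x^n-\mu_y^n}_1\le34^{-n}\qquad\text{if }\sd(x,y)\le r_n.
\]
For $n\ge1$, apply Lemma \ref{lem:scale} to the kernels $\mu^n,\mu^{n+1}$ and the spaces $\X_{n+1}\subset\X_n$, and call the resulting map $f_n$. Define $F$ by \eqref{eq:F} with $\lambda_n=17^n$. If $\sd(x,y)\le r_n$, then
\[
\sum_{m\ge1}\lambda_m\norm{f_m(x)-f_m(y)}\le2\sum_{m<n}17^m+\sum_{m\ge n}2^{-m}\le17^n.
\]
So the series converges absolutely, and $\norm{F(x)-F(y)}\le17^n$ for such pairs. If $\sd(x,y)>2r_{n+2}$, then $\norm{F(x)-F(y)}\ge17^n/8$ by Lemma \ref{lem:glue}. Thus $F$ is a coarse embedding.
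\end{proof}

Note that the control functions of this embedding do not depend on $\X$.

\section{Snowflakes and compression rates}
\label{sec:rates}

Quantitative forms of property A were used by Tessera \cite{Tes08} to estimate compression in $L_p$. We consider the following one.

\begin{defi}
A metric space $(\M,\sd)$ has \emph{linear property A} with constant $L$ if for every $S>0$ there is a kernel $\{\mu_x^S\}$ of radius $S$ such that
\[
\norm{\mu_x^S-\mu_y^S}_1\le\frac LS\,\sd(x,y)\qquad(x,y\in\M).
\]
\end{defi}

Spaces of finite Nagata dimension have this property. Indeed, suppose that $\{B_i\}$ is a cover by sets of diameter at most $cs$, and that each set of diameter at most $s$ meets at most $N$ of them. Normalize the weights $\max\{\frac s2-\sd(x,B_i),0\}$ to have sum $1$, and place the $i$th weight at a fixed point of $B_i$. This gives a kernel of radius $(c+\frac12)s$ with Lipschitz constant at most $8N/s$. By \cite{LS05}, this covers doubling spaces, metric trees, Euclidean buildings, and their finite products.

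\begin{proof}[Proof of Theorem \ref{thm:D}]
After doubling $L$, we may assume that the kernels take values in $\ell_1(Z)$. Let $\Lambda\eqd50L^2$. For any $R>0$, the kernels of radii $S=R/(50L)$ and $S'=R/2$ satisfy the hypothesis of Lemma \ref{lem:scale}. Given radii $R_n>0$, we thus obtain maps $f_n\colon\M\to B_{\X_n}$ that are $(\Lambda/R_n)$-Lipschitz and satisfy
\[
\dist\big(f_n(x)-f_n(y),\X_{n+1}\big)\ge\tfrac14\qquad\text{if }\sd(x,y)>R_n.
\]
In both parts $F$ is defined by \eqref{eq:F}, and the upper estimates below also give absolute convergence.

For (i), take $R_n=17^{n/\theta}$ and $\lambda_n=17^n=R_n^\theta$ for $n\in\bZ$. Let $t=\sd(x,y)>0$, and choose $n$ with $R_n<t\le R_{n+1}$. Lemma \ref{lem:glue} gives
\[
\norm{F(x)-F(y)}\ge\frac{17^n}8\ge\frac{t^\theta}{136}.
\]
In the other direction,
\[
\sum_m\lambda_m\norm{f_m(x)-f_m(y)}\le2\sum_{m\le n}17^m+\Lambda t\sum_{m>n}R_m^{\theta-1}\le\Big(3+\frac\Lambda{1-17^{-(1-\theta)/\theta}}\Big)t^\theta.
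\]
Since $1-17^{-(1-\theta)/\theta}\ge1-17^{-(1-\theta)}\ge\frac{16}{17}(1-\theta)$, assertion (i) follows.

For (ii), take $R_n=34^{n-1}$ and
\[
\lambda_n\eqd8\sum_{m=0}^n17^{n-m}\rho(34^m)\qquad(n\ge0).
\]
Then $\lambda_{n+1}\ge17\lambda_n$. The Lipschitz constant of $F$ is at most
\[
\Lambda\sum_{n\ge0}\frac{\lambda_n}{R_n}=544\,\Lambda\sum_{m\ge0}\frac{\rho(34^m)}{34^m}=O\Big(L^2\int_1^\infty\frac{\rho(t)}t\,\frac{dt}t\Big),
\]
where the last estimate uses that $\rho$ is non-decreasing. If $\sd(x,y)\ge1$, choose $n\ge0$ with $34^{n-1}<\sd(x,y)\le34^n$. By Lemma \ref{lem:glue},
\[
\norm{F(x)-F(y)}\ge\frac{\lambda_n}8\ge\rho(34^n)\ge\rho(\sd(x,y)).\qedhere
\]
\end{proof}

\begin{rema}\label{rem:sharp}
In Theorem \ref{thm:D}(ii), the exponent $1$ cannot be replaced by any $q>1$. Indeed, let $1<p<q$. The function $\rho(t)=t(1+\log t)^{-1/p}$ satisfies \eqref{eq:BG} with exponent $q$ but not with exponent $p$. By Theorem \ref{thm:BG}, no Lipschitz map from the countably branching tree of infinite height to $\ell_p$ has this compression rate.
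\end{rema}

\section{Concluding remarks and open problems}
\label{sec:conclusion}

The gap between Theorem \ref{thm:A} and an embedding of Hilbert space is a selection problem. A uniformly continuous right inverse of $\Phi$ would embed the Hilbert ball uniformly into $\X$, so by Theorem \ref{thm:BLS} there is none when $\X=T^*$. In Section \ref{sec:coarse} the missing selection was supplied by the domain, through property A. One may ask when it can be supplied by the target. Ostrovskii \cite{Ost09} showed that $\ell_2$ embeds coarsely into every space that has an unconditional basis and finite cotype. We have not been able to remove the first hypothesis.

\begin{prob}
Does $\ell_2$ embed coarsely into every infinite-dimensional Banach space of finite cotype?
\end{prob}

Property A is not necessary in Theorem \ref{thm:C}. Nowak \cite{Now07} constructed locally finite spaces without property A that embed coarsely into $\ell_2$, and Theorem \ref{thm:Ost} applies to them. A coarse counterpart of Theorem \ref{thm:B} would have to account for both sources of examples.

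\begin{prob}
Characterize the separable metric spaces that embed coarsely into every infinite-dimensional Banach space. Is it enough to embed coarsely into both $\ell_2$ and $T^*$?
\end{prob}

Finally, Theorem \ref{thm:B} does not distinguish $\ell_2$ from the other uniformly curved spaces, but the modulus of continuity might.

\begin{prob}
Suppose that $\Y$ is an affine subquotient of every infinite-dimensional Banach space by means of $\frac12$-H\"older maps. Must $\Y$ be isomorphic to a Hilbert space?
\end{prob}

\end{document}
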